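\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\D{\mathbf D}
\def\A{\mathcal A}\def\B{\mathcal B}\def\CC{\mathcal C}\def\E{\mathcal E}
\def\HH{\mathcal H}\def\I{\mathcal I}\def\LL{\mathcal L}\def\NN{\mathcal N}
\def\PP{\mathcal P}\def\RR{\mathcal R}\def\T{\mathcal T}\def\W{\mathcal W}
\def\X{\mathcal X}\def\as{\mathfrak a}\def\eps{\epsilon}
\def\sE{\mathsf E}\def\sJ{\mathsf J}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Pair excitations in the thermodynamic limit]{Pair excitations and the dynamics of the dilute Bose gas in the thermodynamic limit}
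\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time evolution of a three-dimensional Bose gas with small gas parameter $\rho a^3$, in a box whose size is not restricted in terms of $\rho a^3$. The condensate is an arbitrary smooth periodic solution of the Gross--Pitaevskii equation. We prove that, on every bounded time interval, the depletion stays of order $(\rho a^3)^{1/2}$. In every bounded region the exact state is approximated in trace norm by the condensate together with excitations which follow the Bogoliubov--de Gennes equation. If the initial energy is correct to the Lee--Huang--Yang order, we also derive the first correction to the time-dependent Gross--Pitaevskii equation. It has relative size $(\rho a^3)^{1/2}$, describes the action of the pair excitations on the condensate, and depends on the interaction only through its scattering length.
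\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the many-body Schr\"odinger equation for Bosons
\begin{equation}\label{sch}
i\partial_t\psi=\Big(\sum_j\big(-\Delta_{x_j}+V(x_j)\big)+\frac1N\sum_{i<j}v_N(x_i-x_j)\Big)\psi,
\end{equation}
where $v_N(x)=N^{3}v(Nx)$, on the torus $\R^3/L\Z^3$, with a number of particles of order $NL^3$. The density $\rho$ is of order $N$ and the scattering length $a$ is of order $1/N$. Thus the healing length is of order one, and $(\rho a^3)^{1/2}\sim 1/N$. The case $L=1$ is the Gross--Pitaevskii regime. If $L\to\infty$ first, the change of variables $x\to Nx$ turns \eqref{sch} into a gas of low density with the fixed interaction $v$, in the thermodynamic limit.

The theory of Bogoliubov \cite{Bog}, Lee, Huang and Yang \cite{LHY}, Beliaev \cite{Bel} and Wu \cite{Wu} makes three predictions for this gas. The condensate follows a nonlinear Schr\"odinger equation. Particles leave it in pairs, which obey linear equations. These pairs act back on the condensate, at relative order $(\rho a^3)^{1/2}$; see \cite{CD} for the time-dependent formulation. Our goal is to prove these predictions with no upper bound on $L$.

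For a gas occupying a volume of order one much is known. The Gross--Pitaevskii equation was derived by Erd\H os, Schlein and Yau \cite{ESY}, and with rates in \cite{Pi,BOS,BS,BK}. The rigorous study of pair excitations through the states $e^{-\sqrt N\A}e^{-\B}\Omega$ goes back to Grillakis, Machedon and Margetis \cite{GMM}. Our starting point is the paper of Grillakis and Machedon \cite{GM}. It treats $v_N=N^{3\beta}v(N^\beta\cdot)$ with $\beta<2/3$, locally in time, by means of a system in which the pairs are coupled back to the condensate. Norm approximations were obtained for $\beta<1$ by Boccato, Cenatiempo and Schlein \cite{BCS}, and for $\beta=1$ by Caraci, Oldenburg and Schlein \cite{COS}. Corrections of order $1/N$ to the density matrix were derived for $\beta=0$ in \cite{BPPS}.

The dynamical results for large volumes of which we are aware concern a dense gas with weak interactions of fixed range, that is, $\beta=0$. Following \cite{DFPP}, Petrat, Pickl and Soffer \cite{PPS} justified the Bogoliubov evolution when the volume is much smaller than $\rho^{1/3}$. Ferretti and Koskinen \cite{FK} and Ferretti \cite{Fe} studied the leading-order Hartree approximation with the thermodynamic limit taken first. For the dilute gas in the thermodynamic limit we know only of static results, such as the Lee--Huang--Yang energy formula \cite{YY,FS} and the recent preprints \cite{OA} on condensation in the ground state. We do not use them.

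\section{Background and statement of the main result}

We assume that $v\ge0$ is bounded, radial, compactly supported, and bounded below by a positive constant near the origin. No smallness is required. Let $f=1-w$ solve $-2\Delta f+vf=0$ with $f\to1$ at infinity. Then $0\le w\le1$, $\nabla w$ is bounded, and $w=\as/|x|$ for large $|x|$, where $\as$ is the scattering length. Put
\[
f_N=f(N\cdot),\qquad w_N=w(N\cdot),\qquad \mu_N=v_Nf_N,\qquad g=8\pi\as=\int\mu_N .
\]
Fix a smooth function $0\le\eta\le1$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $0<\eps\le1$ define
\begin{gather*}
G_{N,\eps}(r)=Nw_N(r)\eta(|r|/\eps),\qquad G_{\infty,\eps}(r)=\frac{\as\,\eta(|r|/\eps)}{|r|},\\
U_\eps(r)=\frac{2\as\,\eta''(|r|/\eps)}{\eps^2|r|}.
\end{gather*}
The index $\eps$ is dropped when $\eps=1$. For $N\eps$ large,
\begin{equation}\label{G}
-2\Delta G_{N,\eps}=\mu_N-U_\eps,\quad G_{N,\eps}\lesssim|r|^{-1},\quad |\nabla G_{N,\eps}|\lesssim\min(N^2,|r|^{-2}).
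\end{equation}

``Periodic'' always means invariant under $\Z^3$, and a cell is a lattice translate of $Q=[0,1)^3$. Let $V$ be real, smooth and periodic, and let $h=-\Delta+V$. Let $\phi$ be a smooth periodic solution of
\begin{equation}\label{GP}
i\partial_t\phi=h\phi+g|\phi|^2\phi .
\end{equation}
Such solutions exist globally for all smooth data \cite{Bou}. The linearization of \eqref{GP} is the Bogoliubov--de Gennes equation
\begin{equation}\label{BdG}
i\partial_tu=\LL u:=(h+2g|\phi|^2)u+g\phi^2\bar u .
\end{equation}
Its real-linear flow $\mathcal U(t)$ is invertible on Schwartz functions, on smooth periodic functions and on periodic distributions.

Let $L$ be an integer. On the symmetric Fock space over $L^2(\R^3/L\Z^3)$, with vacuum $\Omega$, consider
\begin{gather*}
\HH=\int a_x^*ha_x\,dx+\frac1{2N}\iint v_N(x-y)a_x^*a_y^*a_ya_x\,dxdy,\\
\A(\phi)=\int(\bar\phi a_x-\phi a_x^*)\,dx,\qquad \B(k)=\frac12\iint(\bar k\,a_xa_y-k\,a_x^*a_y^*)\,dxdy .
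\end{gather*}
We work with periodic density matrices $\psi_N$ of finite energy, by which we mean that $\HH$ and $\int a^*a$ have finite expectation. The fluctuation field and its Weyl operators are
\[
b_x=a_x-\sqrt N\phi(x),\qquad \W(u)=e^{b^*(u)-b(u)},\qquad b(u)=\int\bar u(x)b_x\,dx .
\]
In the fluctuation state $\omega_N=e^{\sqrt N\A(\phi)}\psi_Ne^{-\sqrt N\A(\phi)}$ the canonical annihilation operators play the role of $b$, and we keep the letter $b$ for them. Expectations are written $\av{\cdot}$, and $\NN_O=\int_Ob_x^*b_x\,dx$. Define
\begin{gather*}
m_N(x)=\sqrt N\av{b_x},\qquad n_N=\av{\NN_Q},\\
\gamma_N(x,y)=\av{b_y^*b_x},\qquad \alpha_N(x,y)=\av{b_xb_y},
\end{gather*}
and the relative energy per unit volume
\[
\E_N=\frac{\av{\HH}}{L^3}-N\int_Q\Big(\bar\phi h\phi+\frac g2|\phi|^4\Big)-2\Re\int_Q\overline{(h\phi+g|\phi|^2\phi)}\,m_N .
\]

A \emph{state on $\R^3$} is a compatible periodic family $\omega$ of density matrices $\omega^O$ on the Fock spaces over $L^2(O)$, for all cubes $O$, such that $n(\omega)=\av{\NN_Q}<\infty$. Its second moments are denoted by $\gamma,\alpha$. We say that $\omega_N\to\omega$ \emph{locally} if the partial traces $\omega_N^O$ converge to $\omega^O$ in trace norm for every $O$.

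We write $\Psi$ for the square root of the density matrix under consideration, regarded as a vector in the space of Hilbert--Schmidt operators. Inner products are linear in the second variable. A pair $x,y$ is also described by $X=(x+y)/2$ and $r=x-y$. For fields of one and of two variables we set
\[
\tn{\X}^2=\int_Q\|\X(x)\Psi\|^2dx,\qquad \tn{\X}_v^2=\int_Q\int_{\R^3}v_N(r)\|\X(x,y)\Psi\|^2\,drdX .
\]

We can now define the energy of the excitations. For $N\le\infty$ let
\[
K_N(x)=\int\nabla G_N(x-y)\phi(X)^2b_y^*\,dy,\qquad \CC_N(x)=\nabla b_x+K_N(x),
\]
and, with $\gamma,\alpha$ the second moments of the state at hand,
\begin{align*}
p_N={}&\int_Q(V+2g|\phi|^2)\gamma(x,x)\,dx+\Re\int_Q\int U(r)\bar\phi(X)^2\alpha(x,y)\,drdX\\
&-\tn{K_N^*}^2-4\pi\as^2\|\eta'\|_{L^2}^2\int_Q|\phi|^4 .
\end{align*}
For a state on $\R^3$ put
\[
e(\omega,\phi)=\tn{\CC_\infty}^2+p_\infty ,
\]
with the value $+\infty$ if the distribution $\CC_\infty\Psi$ is not locally in $L^2$. This quantity depends on $\omega$ only through $\gamma$ and $\alpha$. It is the finite form of the usual Bogoliubov energy per cell,
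\[
\operatorname{tr}_Q(h+2g|\phi|^2)\gamma+g\Re\int_Q\bar\phi^2\alpha(x,x)+\frac{g^2}4\int_Q|\phi|^4\int\frac{d\xi}{(2\pi)^3|\xi|^2},
\]
whose three terms diverge separately. Finally, put
\begin{equation}\label{source}
\alpha^\eps(X)=\frac1g\int U_\eps(r)\alpha(x,y)\,dr,\qquad \Sigma^\eps=2g\,\gamma(x,x)\phi+g\,\alpha^\eps\bar\phi .
\end{equation}
Integration by parts shows that $\alpha^\eps$ is an average of $\partial_{|r|}(|r|\alpha)$ over $\eps/2\le|r|\le\eps$. Its limit as $\eps\to0$ is therefore the value assigned to $\alpha(x,x)$ by the pseudopotential used in \cite{LHY}.

\begin{theorem}\label{main}
Let $L=L_N$ be any sequence of integers tending to infinity, and let $\psi_N(t)=e^{-it\HH}\psi_N(0)e^{it\HH}$. Define all quantities at time $t$ with respect to $\phi(t)$. Assume
\begin{equation}\label{H1}
\E_N(0)\le C,\qquad n_N(0)\le C,\qquad \omega_N(0)\to\omega_0\ \text{ locally}.
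\end{equation}

\textup{(a)} For every $T$, $\ \sup_N\sup_{|t|\le T}\big(n_N(t)+|\E_N(t)|\big)<\infty$.

\textup{(b)} For every $t$, $\omega_N(t)$ converges locally to the state $\omega_t$ determined by
\begin{equation}\label{transport}
\omega_t\big(\W(\mathcal U(t)u)\big)=\omega_0\big(\W(u)\big),\qquad u\in\mathcal S(\R^3).
\end{equation}

\textup{(c)} Assume in addition that
\begin{equation}\label{H2}
n_N(t)\to n(\omega_t),\qquad \E_N(t)\to e(\omega_t,\phi(t))
\end{equation}
at $t=0$. Then \eqref{H2} holds for all $t$. Also $\gamma_N(t)\to\gamma_t$ locally in trace norm, and $\alpha_N(t)\to\alpha_t$ in $L^2_{\rm loc}$. The solutions of
\begin{equation}\label{phi1}
i\partial_t\phi_1^\eps=\LL\phi_1^\eps+2g\,\gamma_t(x,x)\phi+g\,\alpha_t^\eps\bar\phi,\qquad \phi_1^\eps(0)=0,
\end{equation}
have a limit $\phi_1(t)$ as $\eps\to0$, and
\[
m_N(t)-\mathcal U(t)m_N(0)\to\phi_1(t).
\]
Both limits hold in the sense of distributions, for every $t$.
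\end{theorem}

In particular, if $m_N(0)\to0$ in (c), the one-particle density matrix has the expansion
\[
\frac{\av{a_y^*a_x}}N=\phi(x)\bar\phi(y)+\frac1N\Big(\phi_1(x)\bar\phi(y)+\phi(x)\bar\phi_1(y)+\gamma_t(x,y)\Big)+o\Big(\frac1N\Big)
\]
in the sense of distributions. The next theorem provides initial conditions. In it $\phi=\phi(0)$, and we use the notation
\[
k_N(x,y)=G_N(x-y)\phi(X)^2 .
\]

\begin{theorem}\label{data}
Let $L_N\to\infty$ be arbitrary.

\textup{(a)} Let $\kappa(x,y)$ be smooth, symmetric, periodic and supported in a bounded range of $x-y$. Then the states $e^{-\sqrt N\A(\phi)}e^{-\B(\kappa-k_N)}\Omega$ satisfy \eqref{H1}, with $\omega_0$ quasi-free.

\textup{(b)} Let $e(\omega,\phi)<\infty$, and let $\omega_0$ be the centered quasi-free state with the same second moments as $\omega$. There are states satisfying \eqref{H1} and \eqref{H2} at $t=0$, with $m_N(0)\to0$ in $L^2(Q)$.

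\textup{(c)} Let $M$ be a sufficiently large constant and $J=(h+M+g|\phi|^2)\phi$. Every sequence of periodic ground states of
\[
\HH+M\int a_x^*a_x\,dx-\sqrt N\int(Ja_x^*+\bar Ja_x)\,dx
\]
has a subsequence satisfying \eqref{H1} and \eqref{H2} at $t=0$. Its limit minimizes $e+Mn$.
\end{theorem}

\begin{remark}
Since $L_N$ may grow arbitrarily fast, Theorem \ref{main} covers the limit $L\to\infty$ followed by $\rho a^3\to0$. The amplitude of $\phi$ is arbitrary, so its period is an arbitrary multiple of the healing length. It may have zeros, and it need not be stable. If $\omega_0$ is quasi-free, so is $\omega_t$. Part (b) is then the local form of the Fock space approximations of \cite{GM,BCS,COS}.
\end{remark}

\begin{remark}
Equation \eqref{phi1} is the term of order $1/N$ in the condensate equation of the coupled system in \cite{GM}, with $v_N$ replaced by the pseudopotential. As an illustration take $V=0$, $\phi=\sqrt{\rho_0}e^{-ig\rho_0t}$, and Bogoliubov's vacuum for $\omega_0$. Then $\gamma(x,x)=\frac8{3\sqrt\pi}(\rho_0\as)^{3/2}$ and $\alpha^\eps\to3\gamma(x,x)\phi^2/\rho_0$. Hence $\phi_1=-5ig\gamma(x,x)t\phi$. This changes the frequency of the condensate to
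\[
g\rho_0\Big(1+\frac{40}{3\sqrt\pi}\frac{\sqrt{\rho_0\as^3}}N\Big),
\]
which is Beliaev's formula for the chemical potential.
\end{remark}

\begin{remark}
Condition \eqref{H2} prescribes the energy to the Lee--Huang--Yang order. Quasi-free states miss this order \cite{ESY2}, and the states in Theorem \ref{data}(b) contain a cubic correction. We do not treat hard cores or non-periodic condensates, and we obtain no rate in Theorem \ref{main}(b),(c). We also do not verify the hypotheses for ground states without a symmetry breaking field.
\end{remark}

\section{Guide to the proof}

Errors in the global Fock space norm grow with the volume, so we use only local quantities. Schematically, the Heisenberg equation is
\begin{equation}\label{model}
i\partial_tb=\LL b+\bar\phi\,\varrho+N^{-1/2}\big(2g\phi\,b^*b+b^*\varrho\big).
\end{equation}
The field $\varrho$ measures how far two particles at distance $1/N$ are from the scattering solution. In Section \ref{s:energy} we complete two squares in the energy. This bounds $b$ and $\varrho$ per unit volume, but it does not make $\varrho$ small.

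However, $\sqrt N\varrho$ equals $\int U_\eps\,b_xb_y\,dr$ up to a time derivative and a small error. In Section \ref{s:error} we show that this identity can be tested against a Weyl operator. Thus $\varrho$ disappears from \eqref{model} after averaging in time, which gives part (b).

Part (c) requires the expectation of \eqref{model} multiplied by $\sqrt N$. Trace norm convergence does not control the quadratic terms there, because an event of probability $1/N$ on which $b\sim\sqrt N$ contributes at order one. We therefore consider the part of the energy which is lost in the limit. By Section \ref{s:energy}, it dominates the losses in all the quadratic terms. By energy conservation, those losses bound its growth, and Gronwall's inequality shows that it stays zero. This argument needs an energy identity for the limiting states. We deduce that identity in Section \ref{s:final} by starting the many-body dynamics afresh at each time.

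Several ingredients have precedents. Completing the square in the interaction is used in \cite{BFS,NNRT}, and a nonlinear shift of the field in the kinetic energy is used in \cite{Br}. Energy conservation is combined with a two-body corrector in \cite{Pi,BOS,BS,BK}. The subdivision into boxes in Lemma \ref{quartic} is that of \cite{LY}. Cubic corrections to trial states originate in \cite{YY,BBCS}; for their use with local cutoffs see \cite{BOSA}.

From now on $N$ is large, and times lie in a fixed bounded interval. Implicit constants may depend on that interval, on $v,V,\phi$, and on fixed test functions and cubes. They never depend on $N$, $L$ or $\eps$.

\section{The equations for $b$ and $B$ (self-contained derivation)}

Define the pair fields
\begin{gather*}
A=a_xa_y,\qquad B=b_xb_y,\qquad R=N^{-1/2}\big(A-f_N(r)(A-B)\big),\\
R'=N^{-1/2}\big(A-Nf_N\phi(x)\phi(y)\big)=R+f_N\big(\phi(x)b_y+\phi(y)b_x\big),
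\end{gather*}
and put $\varrho(X)=\int v_N(r)R\,dr$. All our estimates are in terms of
\[
q=1+n_N+\tn{\CC_N}^2+\tn R_v^2 .
\]
Clearly $\tn\varrho^2\lesssim\tn R_v^2$ and $\tn{R'}_v^2\lesssim q$.

Let $\D\X=i\partial_t\X+[\X,\HH]$. This is a derivation, $\D(\X^*)=-(\D\X)^*$, and $i\frac d{dt}\av\X=\av{\D\X}$. In computations with $\D$ we may assume that the total number of particles is bounded, and then all commutators below make sense as quadratic forms. Indeed, truncating this number commutes with $\HH$ and with translations. At fixed $N$ and $L$ the resulting estimates are continuous in the form norm of $\HH$, so the truncation can be removed.

For a smooth $\theta(t,X)$ with bounded spatial support, set
\[
\PP=\iint\theta(t,X)G_{N,\eps}(r)B\,drdX .
\]
If $\X$ is a normally ordered polynomial, let $\{\X\}$ denote the result of inserting $\W(u)$ between its creation and its annihilation operators.

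\begin{lemma}
We have $\D b_x=hb_x+\I_x$, where
\begin{equation}\label{Db}
\begin{aligned}
\I_x={}&\frac1N\int v_N(x-z)a_z^*a_za_x\,dz-\sqrt Ng|\phi|^2\phi(x)\\
={}&O(N^{-3/2})+\int\mu_N(x-z)\phi(x)\phi(z)b_z^*\,dz\\
&+\int v_N(x-z)\big(\bar\phi(z)+N^{-1/2}b_z^*\big)R'(x,z)\,dz ,
\end{aligned}
\end{equation}
and the $O(N^{-3/2})$ term is a scalar. For $N\eps$ large,
\begin{equation}\label{DP}
\D\PP=\sqrt N\int\theta\varrho-\iint\theta U_\eps B+\RR,
\end{equation}
where
\[
\RR=\iint G_{N,\eps}\Big[\big(i\partial_t-\tfrac12\Delta_X+V(x)+V(y)\big)\theta\Big]B+2\iint\theta G_{N,\eps}\I_xb_y .
\]
For a smooth $u(t,x)$ with bounded spatial support, $\W=\W(u)$ satisfies
\begin{equation}\label{DW}
\begin{aligned}
\D\W={}&\{\D b^*(u)-\D b(u)\}-\tfrac i2\big(\partial_t\|u\|_2^2\big)\W\\
&+\frac1{2N}\iint v_N\big(\bar u(x)\bar u(y)\W A-u(x)u(y)A^*\W\big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
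The first line of \eqref{Db} follows from the commutation relations and \eqref{GP}. For the second expression, insert $a_za_x=Nf_N\phi(x)\phi(z)+\sqrt NR'$ and use $\mu_N*|\phi|^2=g|\phi|^2+O(N^{-2})$.

Since $[b_x,\I_y]=N^{-1}v_NA$, we have
\[
\D B=(h_x+h_y)B+N^{-1}v_NA+\I_xb_y+\I_yb_x .
\]
Now \eqref{DP} follows from $\Delta_x+\Delta_y=2\Delta_r+\frac12\Delta_X$, from \eqref{G}, and from
\[
\mu_NB+v_Nw_NA=\sqrt Nv_NR .
\]

Finally, write $\W=e^{-\|u\|_2^2/2}e^{b^*(u)}e^{-b(u)}$. The commutator
\[
[b(u),\D b(u)]=N^{-1}\iint v_N\bar u(x)\bar u(y)A
\]
commutes with $b(u)$. Hence $\D e^{\pm b(u)}=\big(\pm\D b(u)+\frac12[b(u),\D b(u)]\big)e^{\pm b(u)}$. This identity and its adjoint give \eqref{DW}.
\end{proof}

\section{Estimates}

This section and the next concern a fixed time. For $F$ supported in $O$ we will constantly use
\begin{equation}\label{ccr}
\begin{gathered}
\|b^*(F)\chi\|^2=\|F\|_2^2\|\chi\|^2+\|b(F)\chi\|^2,\\
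\|b(F)\chi\|\le\int|F(y)|\,\|b_y\chi\|\,dy\le\|F\|_2\|\NN_O^{1/2}\chi\| .
\end{gathered}
\end{equation}
Let $B(F)=\iint Fb_xb_y$, with $F$ symmetric and supported in $O\times O$. Moving one factor $b$ to the left and using \eqref{ccr} gives
\begin{equation}\label{pair1}
|(\chi',B(F)\chi)|\le\big\|(\|F\|_{\rm op}^2\NN_O+\|F\|_2^2)^{1/2}\chi'\big\|\,\|\NN_O^{1/2}\chi\| .
\end{equation}
Applying this in each eigenspace of $\NN_O$, and computing $[B(F),B(F)^*]$, we get
\begin{equation}\label{pair2}
\begin{aligned}
\|B(F)\chi\|&\le\|F\|_{\rm op}\|\NN_O\chi\|+\|F\|_2\|\NN_O^{1/2}\chi\|,\\
\|B(F)^*\chi\|&\le\|B(F)\chi\|+2\|F\|_2\|(1+\NN_O)^{1/2}\chi\| .
\end{aligned}
\end{equation}

\begin{lemma}\label{transl}
For $|z|\le1$ we have $\tn{b_{\cdot+z}-b}^2\lesssim|z|\,q$.
\end{lemma}

\begin{proof}
Put
\begin{equation}\label{c}
c_x=b_x+\int k_N(x,y)b_y^*\,dy .
\end{equation}
Then $\nabla c_x=\CC_N(x)+\frac12\int G_N(r)\nabla(\phi^2)(X)b_y^*\,dy$, so $\tn{\nabla c}^2\lesssim q$. By \eqref{G}, $\|k_N(x+z,\cdot)-k_N(x,\cdot)\|_2^2\lesssim|z|$. Now apply \eqref{ccr}.
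\end{proof}

The next lemma is our only bound on a higher moment.

\begin{lemma}\label{quartic}
For a fixed cube $O$ we have $\av{\NN_O^2}\lesssim Nq$.
\end{lemma}

\begin{proof}
We first show that the Neumann energy of $n\ge2$ particles in $O$, with interaction $N^{-1}v_N$, is $\gtrsim n^2/N$. After rescaling, we need the lower bound $cn^2/\lambda^3$ for the interaction $v$ in a cube of large side $\lambda$. Let $v\gtrsim1$ on $|x|\le2d$.

In a cube of side $\ell\ge d$, the Sobolev--Poincar\'e inequality shows that the mean $\overline F$ of a function $F$ satisfies
\[
|\overline F|^2\lesssim\int|\nabla F|^2+\int v(x-y)|F(x)|^2dx
\]
for every $y$ in the cube. By Poincar\'e's inequality, two particles then have energy $\gtrsim\ell^{-3}$. Forming disjoint pairs, $k$ particles have energy $\gtrsim(k-1)\ell^{-3}$. If instead $\ell\le d$, their energy is $\gtrsim k(k-1)$.

Divide the large cube into $j^3$ equal cubes, where
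\[
j=\min\big(\lfloor(n/2)^{1/3}\rfloor,\lceil\lambda/d\rceil\big),
\]
and drop interactions between different cubes. If $j=\lceil\lambda/d\rceil$, the energy is $\gtrsim n^2j^{-3}-n$. Otherwise it is $\gtrsim(n-j^3)j^3\lambda^{-3}$. Both quantities are $\gtrsim n^2\lambda^{-3}$.

Now let $\nu=\int_Oa_x^*a_x\,dx$, $\bar\nu=N\int_O|\phi|^2$, $P_k=1(\nu\ge k)$ and $y_k=\av{\nu P_k}$. Then
\[
y_k=\int_O\|P_{k-1}a_x\Psi\|^2dx\le2\av{\NN_O}+2\bar\nu\av{P_{k-1}} .
\]
For $k>k_0:=\lceil4\bar\nu\rceil+1$ the last term is at most $y_{k-1}/2$. Iterating $N$ times, and fixing $k=k_0+N+2$, we obtain
\begin{equation}\label{tail}
N\av{P_{k-2}}\le y_{k-2}\lesssim q .
\end{equation}
Since $k\sim N$, expanding $b=a-\sqrt N\phi$ gives
\[
\iint_{O^2}\|(1-P_k)b_xb_y\Psi\|^2\lesssim N\av{\NN_O},\qquad
\iint_{O^2}\|P_kb_xb_y\Psi\|^2\lesssim\av{\nu^2P_k}.
\]
In the first bound only $b_x$ is expanded. By the Neumann bound,
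\[
\frac{\av{\nu^2P_k}}N\lesssim\int_O\|P_{k-1}\nabla a_x\Psi\|^2+\frac1N\iint_{O^2}v_N\|P_{k-2}A\Psi\|^2 .
\]
It remains to bound the right side by $q$. Its last term is $\lesssim\tn{R'}_v^2+N\av{P_{k-2}}\lesssim q$.

In the first term write $\nabla a=\sqrt N\nabla\phi+\CC_N-K_N$. Only $K_N(x)=b^*(F_x)$ needs attention. Here $\|F_x\|_2^2\lesssim N$, and $F_x(y)$ has an integrable majorant depending on $x-y$. The operator $b^*(1_{O^c}F_x)$ commutes with $P_{k-1}$, and
\[
P_{k-1}b^*(1_OF_x)=a^*(1_OF_x)P_{k-2}+O(\sqrt N)P_{k-1}.
\]
By \eqref{ccr}, for both $a$ and $b$, and Young's inequality,
\[
\int_O\|P_{k-1}K_N\Psi\|^2\lesssim N\av{P_{k-2}}+y_{k-2}+n_N .
\]
This is $\lesssim q$ by \eqref{tail}.
\end{proof}

\begin{lemma}\label{compact}
A sequence of states with $q$ bounded has a locally convergent subsequence. Suppose $q$ is bounded and $\omega_N\to\omega$ locally, and put $\delta_N=n_N-n(\omega)$. Let $O$ be a cube made of cells, and let $\mathfrak Q$ be a quadratic form on its Fock space with $|\mathfrak Q|\le C_1\NN_O+C_2$. Then
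\begin{equation}\label{defect}
|\av{\mathfrak Q}_{\omega_N}-\av{\mathfrak Q}_\omega|\le C_1|O|\delta_N+o(1).
\end{equation}
If $\mathfrak Q\ge0$, then $\liminf\av{\mathfrak Q}_{\omega_N}\ge\av{\mathfrak Q}_\omega$. If $\delta_N\to0$, then $\gamma_N\to\gamma$ locally in trace norm and $\alpha_N\to\alpha$ in $L^2_{\rm loc}$.
\end{lemma}

\begin{proof}
Divide $O$ into cubes of side $\ell$. By Lemma \ref{transl}, the expected number of excitations in $O$ orthogonal to the corresponding step functions is $\lesssim\ell$. Also $\av{\NN_O}\lesssim1$. Thus $\omega_N^O$ is concentrated, up to an arbitrarily small trace, on a fixed finite-dimensional space. A diagonal argument gives the subsequence.

By the Powers--St\o rmer inequality, $\Psi_N=(\omega_N^O)^{1/2}$ converges in norm to $\Psi=(\omega^O)^{1/2}$. It converges weakly in the form domain of $\NN_O$. Therefore
\[
\mathfrak Q(\Psi_N)-\mathfrak Q(\Psi)=\mathfrak Q(\Psi_N-\Psi)+o(1).
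\]
Apply this both to $\mathfrak Q$ and to $\NN_O$ to obtain the two inequalities. If $\delta_N\to0$, the convergence in the form domain is strong. This gives the last assertion, using \eqref{pair1} for $\alpha_N$.
\end{proof}

We will need bounded approximations of $b$. Call a field \emph{tame} if it is a finite sum
\[
Y(X)=\sum_j\vartheta_j(X)\W(u_j(\cdot-X)),
\]
with $\vartheta_j$ smooth and periodic and $u_j\in C_c^\infty(\{|x|<1\})$. Since $b_y\W(u)=\W(u)(b_y+u(y))$, a tame field satisfies
\begin{equation}\label{tame}
\|Y\chi\|\lesssim\|\chi\|,\qquad\|b_yY\chi\|\lesssim\|b_y\chi\|+\|\chi\| .
\end{equation}
Also $\|\nabla Y(X)\chi\|\lesssim\|(1+\NN_O)^{1/2}\chi\|$ if $O$ contains the unit ball around $X$.

In any state on $\R^3$, $\tn{b-Y}$ can be made arbitrarily small. To see this, let $j$ be a real mollifier and write $j*b=\Phi_1+i\Phi_2$ with $\Phi_1,\Phi_2$ self-adjoint. The tame fields
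\begin{equation}\label{sin}
Y=\tau^{-1}\big(\sin\tau\Phi_1+i\sin\tau\Phi_2\big)
\end{equation}
converge to $j*b$ as $\tau\to0$, and $j*b\to b$ as the support of $j$ shrinks.

\section{The reduced energy}\label{s:energy}

For a tame field $Y$ define
\begin{gather*}
Z(X)=N\phi^2+2\sqrt N\phi Y,\qquad R^Y=N^{-1/2}(A-f_NZ),\\
\CC^Y(x)=\nabla b_x+\frac1N\int\nabla G_N(x-y)b_y^*Z(X)\,dy .
\end{gather*}
Note that $\CC^0=\CC_N$. We have
\begin{equation}\label{ABZ}
N^{-1/2}(A-B-Z)=\phi(x)b_y+\phi(y)b_x-2\phi(X)Y(X)+O(N^{-1/2})
\end{equation}
on the support of $v_N$. By Lemma \ref{transl}, it follows that
\begin{equation}\label{RY}
\tn{R^Y-R}_v\lesssim\tn{b-Y}+(q/N)^{1/2},
\end{equation}
with a constant independent of $Y$.

\begin{proposition}\label{identity}
For each tame $Y$,
\[
\E_N=\tn{\CC^Y}^2+\tfrac12\tn{R^Y}_v^2-2g\tn{\phi(b-Y)}^2+p_N+O(N^{-1/2}q).
\]
\end{proposition}

\begin{proof}
All integrals are per cell. Let $\kappa_N=N^2\|\nabla w_N\|_2^2$. The scattering equation gives $\int v_Nf_N^2=g-2\kappa_N/N$. Hence the interaction energy is
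\[
\frac{\tn A_v^2}{2N}=\frac12\tn{R^Y}_v^2+\frac1N\Re\iint\mu_N\av{A^*Z}-\frac g{2N}\tn Z^2+\frac{\kappa_N}{N^2}\tn Z^2 .
\]
Split $A=(A-B)+B$, where $A-B=N\phi(x)\phi(y)+\sqrt N(\phi(x)b_y+\phi(y)b_x)$. Since $\mu_N$ is even and supported in $|r|\lesssim1/N$, Taylor expansion of $\phi$ and Lemma \ref{transl} give
\begin{align*}
&\frac1N\Re\iint\mu_N\av{(A-B)^*Z}-\frac g{2N}\tn Z^2\\
&\quad=\frac{gN}2\int|\phi|^4+2g\Re\int|\phi|^2\bar\phi\,m_N\\
&\qquad+2g\tn{\phi b}^2-2g\tn{\phi(b-Y)}^2+O(N^{-1/2}q).
\end{align*}
The terms of order $\sqrt N$ containing $Y$ have cancelled. Expanding the one-body energy, we are left with
\begin{equation}\label{half}
\begin{aligned}
\E_N={}&\tfrac12\tn{R^Y}_v^2-2g\tn{\phi(b-Y)}^2+\int(V+2g|\phi|^2)\gamma_N(x,x)\\
&+\tn{\nabla b}^2+\frac1N\Re\iint\mu_N\av{B^*Z}+\frac{\kappa_N}{N^2}\tn Z^2+O(N^{-1/2}q).
\end{aligned}
\end{equation}

Next expand $\tn{\CC^Y}^2$. Its cross term is $\frac2N\Re\iint\nabla G_N\cdot\av{(\nabla_xB)^*Z}$. We have $\nabla_x=\nabla_r+\frac12\nabla_X$, and the part with $\nabla_X$ is odd in $r$. By \eqref{G}, the cross term equals
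\[
\frac1N\Re\iint(\mu_N-U)\av{B^*Z}.
\]
In the square of the second term of $\CC^Y$ use $b_yb_{y'}^*=\delta(y-y')+b_{y'}^*b_y$. By \eqref{tame} and $\|\nabla G_N\|_1\lesssim1$, this square equals
\[
N^{-2}\|\nabla G_N\|_2^2\tn Z^2+\tn{K_N^*}^2+O(N^{-1/2}q).
\]
A calculation in polar coordinates gives $\kappa_N-\|\nabla G_N\|_2^2=-4\pi\as^2\|\eta'\|_2^2$. Finally, up to $O(N^{-1/2}q)$ we may replace $Z$ by $N\phi^2$ in $N^{-2}\tn Z^2$ and, by \eqref{ccr} and \eqref{tame}, in $N^{-1}\iint U\av{B^*Z}$. Substitution in \eqref{half} finishes the proof.
\end{proof}

\begin{proposition}\label{lower}
For $M$ large enough, depending only on $v,V,\phi$,
\begin{equation}\label{coercive}
cq-C\le\E_N+Mn_N\le Cq
\end{equation}
with $c>0$. If $q$ is bounded and $\omega_N\to\omega$ locally, then
\begin{equation}\label{liminf}
d_N:=\E_N-e(\omega,\phi)+M\delta_N\ \ge\ \delta_N+\tfrac14\tn R_v^2-o(1).
\end{equation}
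In particular $e(\omega,\phi)<\infty$ and $\liminf d_N\ge0$.
\end{proposition}

\begin{proof}
We have $|p_N|\lesssim1+n_N$. Proposition \ref{identity} and \eqref{RY} with $Y=0$ therefore give \eqref{coercive}.

For \eqref{liminf}, fix $Y$ and a mollifier $j\ge0$. Since $\|\nabla G_N-\nabla G_\infty\|_1\to0$, and the part of $\CC^Y$ containing $Y$ carries a factor $N^{-1/2}$, we have $\tn{j*(\CC^Y-\CC_\infty)}\to0$. Lemma \ref{compact} gives $\liminf\tn{\CC^Y}\ge\tn{j*\CC_\infty}_\omega$. Shrinking the support of $j$,
\[
\liminf\tn{\CC^Y}\ge\tn{\CC_\infty}_\omega .
\]
Also $\tn{K_N^*-K_\infty^*}\to0$, so \eqref{defect} gives
\[
p_N\ge p_\infty(\omega)-C\delta_N-o(1),\qquad\tn{b-Y}^2\le\tn{b-Y}_\omega^2+C\delta_N+o(1),
\]
with $C$ independent of $Y$. Proposition \ref{identity} and \eqref{RY} now imply
\[
\E_N\ge e(\omega,\phi)+\tfrac14\tn R_v^2-C\delta_N-C\tn{b-Y}_\omega^2-o(1).
\]
Since $\tn{b-Y}_\omega$ is arbitrarily small and $\delta_N\ge-o(1)$, any $M\ge C+1$ will do.
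\end{proof}

\section{Estimates for the error term}\label{s:error}

Let $O$ be a cube containing the $3$-neighborhood of the spatial support of $\theta$, and put
\[
[\chi]=\|(1+\NN_O)^{1/2}\chi\|+N^{-1/2}\|\NN_O\chi\| .
\]
By Lemma \ref{quartic}, $[\Psi]\lesssim q^{1/2}$.

\begin{lemma}\label{remainder}
For every $\chi$, $\ |(\chi,\PP\Psi)|+|(\chi,\RR\Psi)|\lesssim\eps^{1/2}q^{1/2}[\chi]$.
\end{lemma}

\begin{proof}
Since $\|G_{N,\eps}\|_2\lesssim\eps^{1/2}$, the bound for $\PP$ and for the first term of $\RR$ follows from \eqref{pair1}. The second term of $\RR$ is $2\int\I_x\beta_x\,dx$, where $\beta_x=\int\theta G_{N,\eps}b_y\,dy$. By \eqref{ccr}, both $\beta_x$ and $\beta_x^*$ are bounded by $C\eps^{1/2}(1+\NN_O)^{1/2}$.

Insert the second expression in \eqref{Db}. For its first two terms, let $\beta_x$ act on $\Psi$. Since $\beta_x$ commutes with $R'$, the last term contributes
\[
2\iint v_N(x-z)\Big(\beta_x^*\big(\phi(z)+N^{-1/2}b_z\big)\chi,\ R'(x,z)\Psi\Big)dxdz .
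\]
Conclude by Cauchy--Schwarz and $\int_O\|(1+\NN_O)^{1/2}b_z\chi\|^2dz=\|\NN_O\chi\|^2$.
\end{proof}

\begin{proposition}\label{mean}
Let $\theta$ be smooth and periodic, $s\le t$, and $N\eps$ large. Then
\[
\Big|\int_s^t\!\int_Q\theta\big(\sqrt N\av\varrho-g\alpha_N^\eps\big)\Big|\lesssim\eps^{1/2}\Big(q(s)+q(t)+\int_s^tq\Big).
\]
\end{proposition}

\begin{proof}
Multiply $\theta$ by a bump function whose lattice translates sum to $1$. Integrate the expectation of \eqref{DP} in time, and use Lemma \ref{remainder} with $\chi=\Psi$.
\end{proof}

The following proposition is the key to part (b).

\begin{proposition}\label{weyl}
Assume that $q(t)$ is bounded. If $\theta(t,x)$ and $u(t,x)$ are smooth with bounded spatial support, then
\[
\Big|\int_s^t\Big\langle\W(u)\int\theta\varrho\Big\rangle\Big|\lesssim N^{-1/20}.
\]
\end{proposition}

\begin{proof}
Differentiating $\W\PP$ would produce moments which $q$ does not control, so we insert a cutoff. Enlarge $O$ to contain the $3$-neighborhood of the support of $u$ as well. Take $\zeta\in C_c^\infty$ with $0\le\zeta\le1$ and $\zeta=1$ on $O$. Put
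\begin{gather*}
\eps=N^{-3/10},\qquad\nu=\int\zeta^2a_x^*a_x\,dx,\qquad\sigma=\exp(-N^{-11/10}\zeta^2),\\
\Theta=\exp(-N^{-11/10}\nu),\qquad\T=\W\Theta .
\end{gather*}
Then $a_x\Theta=\sigma(x)\Theta a_x$, and consequently
\begin{equation}\label{shift}
b_x\T^*=\T^*b_x',\qquad b_x'=\sigma(b_x-u)+(\sigma-1)\sqrt N\phi .
\end{equation}
On $O$, $\sigma$ is constant and $b'-\sigma b$ is a bounded function. Hence $[\T^*\Psi]\lesssim1$.

The kernel of $\PP$ has operator norm $\lesssim\eps^2$ and $L^2$ norm $\lesssim\eps^{1/2}$. Let $\PP'$ be $\PP$ with $b$ replaced by $b'$. By \eqref{pair2} and Lemma \ref{quartic},
\begin{equation}\label{Psmall}
\|\PP\Psi\|+\|\PP'\Psi\|\lesssim\eps^2N^{1/2}+\eps^{1/2}\lesssim N^{-1/10}.
\end{equation}

We claim that
\begin{equation}\label{claim}
|\av{(\D\T)\PP}|\lesssim N^{9/20}.
\end{equation}
We have $\D\T=(\D\W)\Theta+\W[\Theta,\HH]$, where
\[
[\Theta,\HH]=\int\nabla\sigma\cdot(a_x^*\Theta\nabla a_x-\nabla a_x^*\Theta a_x)\,dx .
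\]
Note that $u=0$ on the support of $\nabla\sigma$. For $\D\W$ use \eqref{DW}, with
\[
\D b(u)=\int(i\partial_t\bar u+h\bar u)a_x\,dx+\frac1N\iint v_N\bar u(x)a_y^*A+O(\sqrt N),
\]
where the last term is a scalar. Move $\Theta$ next to $\W$. Then $\D\T$ is a finite sum of terms $\int\sE^*\T\sJ\,d\pi$ and $\int\sJ^*\T\sE\,d\pi$. Up to bounded scalar coefficients, the possibilities are
\[
\begin{array}{lll}
\sE=1,&\sJ=a_y\text{ or }\sqrt N,&d\pi=dy\text{ on }O,\\
\sE=N^{-1}A,&\sJ=a_y\text{ or }1,&d\pi=v_N\,dxdy\text{ on }O^2,\\
\sE=N^{-1/2}\nabla a_y,&\sJ=\sqrt N\,\nabla\sigma(y)a_y,&d\pi=dy\text{ on }\operatorname{supp}\zeta .
\end{array}
\]
In each case $\int\|\sE\Psi\|^2d\pi\lesssim1$, because $\tn{R'}_v\lesssim1$ and $\tn{K_N}^2\lesssim N$. Also $\int\sJ^*\sJ\,d\pi\lesssim N+\nu$. Since $\nu\Theta^2\le N^{11/10}$ and $\W^*a_y=(a_y+u(y))\W^*$, it follows that
\[
\int\big(\|\T\sJ\chi\|^2+\|\T^*\sJ\chi\|^2\big)d\pi\lesssim N^{11/10}\|\chi\|^2 .
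\]

A term of the first kind thus contributes $\lesssim N^{11/20}\|\PP\Psi\|$ to \eqref{claim}. Since $\sE$ commutes with $\PP$, a term of the second kind contributes $\int(\PP^*\T^*\sJ\Psi,\sE\Psi)\,d\pi$. Apply the second inequality of \eqref{pair2}, and move all annihilation operators through $\T^*\sJ$ by \eqref{shift}. The result is
\[
\lesssim N^{11/20}\Big(\|\PP'\Psi\|+\eps^{1/2}\Big(1+\int_O\|b_x'\Psi\|^2dx\Big)^{1/2}\Big).
\]
By \eqref{Psmall}, this proves \eqref{claim}.

Now integrate $i\frac d{dt}\av{\T\PP}=\av{(\D\T)\PP}+\av{\T\D\PP}$ and use \eqref{DP}. By Lemma \ref{remainder} with $\chi=\T^*\Psi$, the boundary terms and the term with $\RR$ are $O(1)$. By \eqref{pair1}, the term with $U_\eps$ is $\lesssim\eps^{-3/2}=N^{9/20}$. Dividing by $\sqrt N$ gives the assertion with $\T$ in place of $\W$. Finally,
\[
\|(\W^*-\T^*)\Psi\|^2\le N^{-11/10}\|\nu^{1/2}\W^*\Psi\|^2\lesssim N^{-1/10},
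\]
and $\tn\varrho\lesssim1$.
\end{proof}

\section{The evolution of the fluctuations}

Let $\Sigma_N=i\partial_tm_N-\LL m_N$, and let $\theta$ be smooth and periodic. Take the expectation of \eqref{Db}, multiply by $\sqrt N\bar\theta$, and express $R'$ through $R$. We obtain
\[
\int_Q\bar\theta\,\Sigma_N=\int_Q\bar\theta\Big(2g\phi\,\gamma_N(x,x)+\sqrt N\bar\phi\av\varrho+\av{b^*\varrho}\Big)+O(N^{-1/2}q).
\]
In the terms which carry a factor $\sqrt N$ we have moved only smooth coefficients, by a distance $O(1/N)$. In the others we have used Lemma \ref{transl}. Let $\Sigma_N^\eps$ be \eqref{source} with $\gamma_N,\alpha_N$ in place of $\gamma,\alpha$. By Proposition \ref{mean},
\begin{equation}\label{star}
\Big|\int_s^t\!\int_Q\bar\theta\big(\Sigma_N-\Sigma_N^\eps-\av{b^*\varrho}\big)\Big|\lesssim\eps^{1/2}\Big(q(s)+q(t)+\int_s^tq\Big).
\end{equation}
The operator $\LL$ is symmetric for the real inner product. So every smooth periodic solution $u$ of \eqref{BdG} satisfies
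\begin{equation}\label{dual}
\frac d{dt}\Im\int_Q\bar u\,m_N=-\Re\int_Q\bar u\,\Sigma_N .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Fix $M$ as in Proposition \ref{lower}, for the whole time interval. The function $u_M=\partial_t\phi-iM\phi$ solves \eqref{BdG}. Energy and particle number are conserved both by $e^{-it\HH}$ and by \eqref{GP}. Hence $\E_N+Mn_N+2\Im\int_Q\bar u_Mm_N$ is constant, and
\begin{equation}\label{dE}
\frac d{dt}(\E_N+Mn_N)=2\Re\int_Q\bar u_M\Sigma_N .
\end{equation}
By \eqref{pair1}, the terms $\Sigma_N^\eps$ and $\av{b^*\varrho}$ in \eqref{star} contribute at most $C_\eps\int q$. Therefore \eqref{coercive} gives
\[
q(t)\le Cq(0)+C\eps^{1/2}q(t)+C_\eps\Big|\int_0^tq\Big| .
\]
Fix $\eps$ small. Gronwall's inequality yields
\begin{equation}\label{apriori}
q(t)\lesssim q(0),
\end{equation}
and $q(0)$ is bounded by \eqref{H1} and \eqref{coercive}.
\end{proof}

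\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $\|u\|_*=\sum_{z\in\Z^3}\|u\|_{L^2(Q+z)}$. By \eqref{ccr} and the Weyl relations,
\[
\|(\W(u)-\W(u'))\Psi\|\lesssim(1+\|u\|_2)\|u-u'\|_* .
\]
So the characteristic function of a state on $\R^3$ extends continuously to Schwartz functions, which gives \eqref{transport} its meaning.

Let $u(t,x)$ be smooth with bounded spatial support, and put $F=i\partial_tu-\LL u$. By \eqref{Db},
\[
\D b(u)=g\int(\phi^2\bar u\,b_x^*-\bar\phi^2u\,b_x)\,dx-b(F)+\int\bar u\bar\phi\,\varrho+\X ,
\]
where $\av{\{\X\}}$ and $\av{\{\X^*\}}$ are $O(N^{-1/2})$. Indeed, $\X$ consists of the term $N^{-1/2}b^*R'$, and of constants and terms linear in $b,b^*,R$ with coefficients $O(1/N)$.

The first integral is skew-adjoint. It therefore also appears in $\D b^*(u)=-(\D b(u))^*$, and it cancels in \eqref{DW}. In the second line of \eqref{DW} we can replace $A/N$ by $f_N\phi(x)\phi(y)$, with an error $O(N^{-1/2})$. The coefficient of $\W$ is then
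\[
\frac g2\int(\phi^2\bar u^2-\bar\phi^2u^2)-\frac i2\partial_t\|u\|_2^2=-i\Im\int\bar uF ,
\]
up to $O(1/N)$. Proposition \ref{weyl}, applied with $u$ and with $-u$, handles the terms containing $\varrho$ and $\varrho^*$. Thus
\[
\limsup_N\Big|\av{\W(u)}\big|_0^t\Big|\le C\Big|\int_0^t(1+\|u\|_2)\|F\|_*\Big| ,
\]
with $C$ independent of $u$.

Apply this to a Schwartz solution of \eqref{BdG} multiplied by $\eta(|x|/\ell)$, and let $\ell\to\infty$. We find that every local limit point of $\omega_N(t)$ satisfies \eqref{transport}. A density matrix is determined by its characteristic function, so Lemma \ref{compact} finishes the proof.
\end{proof}

Both proofs apply with any initial time in place of $0$.

\section{The initial conditions}

On the support of $v_N$ we have $k_N=Nw_N\phi(X)^2$, and so
\begin{equation}\label{RYk}
R^Y=N^{-1/2}(B+k_N)+2w_N\phi Y+N^{-1/2}(A-B-Z).
\end{equation}
We use the following standard facts on quasi-free states \cite{DG}. Suppose $\gamma$ is trace class, $\alpha$ is symmetric and Hilbert--Schmidt, and the value which they assign to $\av{\X^*\X}$ is nonnegative for all $\X=b(F)+b^*(F')$. Then $\gamma,\alpha$ are the second moments of a unique centered quasi-free density matrix. In such a state, Wick's rule gives $\av{\NN_O^2}\lesssim(1+\av{\NN_O})^2$ and
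\begin{equation}\label{wick}
\|(B+k_N)\Psi\|^2=|\alpha+k_N|^2+\gamma(x,x)\gamma(y,y)+|\gamma(x,y)|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{data}(a)]
Put $k=\kappa-k_N$. Conjugation by $e^{\B(k)}$ sends $b$ to $\mathrm{ch}(k)b+\mathrm{sh}(k)b^*$, where
\[
\mathrm{ch}(k)=\sum_j\frac{(k\bar k)^j}{(2j)!},\qquad\mathrm{sh}(k)=\sum_j\frac{(k\bar k)^jk}{(2j+1)!}.
\]
As functions of $x-y$, the kernel $k$ has a majorant in $L^1\cap L^2$, and $\nabla_xk$ has one in $L^1$, uniformly in $N$. After conjugation, the field \eqref{c} applied to $\Omega$ is the one-particle vector with kernel
\[
\kappa+(\mathrm{sh}(k)-k)+k_N\big(\overline{\mathrm{ch}(k)}-1\big).
\]
Its $x$-gradient is bounded in $L^\infty_xL^2_y$. The kernels $\gamma_N$ and $\alpha_N+k_N=\frac12\mathrm{sh}(2k)+k_N$ are uniformly bounded. By \eqref{RYk} with $Y=0$, \eqref{wick} and \eqref{ABZ}, $q$ is bounded. The power series show that $\gamma_N$ and $\alpha_N$ converge in $L^2_{\rm loc}$. Hence the characteristic functions converge, and \eqref{H1} follows from \eqref{coercive} and Lemma \ref{compact}.
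\end{proof}

\begin{proof}[Proof of Theorem \ref{data}(b)]
It suffices to achieve the required limits up to an arbitrarily small error. A diagonal argument, together with \eqref{coercive} and Lemma \ref{compact}, then gives the result.

\emph{Step 1: kernels of finite range.} Take a real $j\in C_c^\infty$ with $\int j^2=1$, and let $j_z(x)=\ell^{-3/2}j((x-z)/\ell)$. Multiply $\gamma$ and $\alpha$ by $\int j_z(x)j_z(y)\,dz$. This amounts to replacing $b$ by $j_zb$ in every quadratic expression and integrating over $z$. It preserves positivity, periodicity and $n$. The field $\CC_\infty(x)$ is replaced by
\[
j_z(x)\CC_\infty(x)+\nabla j_z(x)b_x+\int\nabla G_\infty(r)\phi(X)^2\big(j_z(y)-j_z(x)\big)b_y^*\,dy .
\]
The last two terms have norm $O(1/\ell)$ after integration in $z$, since $|r||\nabla G_\infty|\in L^2$. Hence $e$ and the second moments converge to their original values as $\ell\to\infty$.

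We may therefore assume that $\gamma,\alpha$ have finite range. Their periodizations to the torus satisfy the positivity condition. To check this, restrict an $L$-periodic test function to a large box and divide by the volume of the box. They define a quasi-free state on the torus, which agrees with $\omega_0$ on any fixed cube for large $L$.

\emph{Step 2: the pair function at distance $1/N$.} Let $l=k_\infty-k_N$. This symmetric kernel is supported in $|r|\lesssim1/N$, and $\|l(x,\cdot)\|_2\lesssim N^{-1/2}$. Let $\tilde b$ be an independent field in its vacuum. Then
\[
b'=b+lb^*+l\tilde b
\]
satisfies the canonical commutation relations. Consider the centered quasi-free state with the second moments of $b'$.

Put $c=b+k_\infty b^*$ and $c'=b'+k_Nb'^*$. Then
\[
c'\Psi=c\Psi+k_N\bar l\,(b+\tilde b^*)\Psi .
\]
Since $k_N$ and $\nabla_xk_N$ have integrable majorants, $c'\Psi\to c\Psi$ in $H^1_{\rm loc}$. Also $b'\Psi\to b\Psi$ in $L^2_{\rm loc}$. Thus, in the new state, the second moments converge and
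\begin{equation}\label{step2}
n_N\to n(\omega),\qquad\tn{\CC_N}^2+p_N\to e(\omega,\phi).
\end{equation}
We claim that also
\begin{equation}\label{step2b}
N^{-1}\tn{B+k_N}_v^2\to0 .
\end{equation}
Indeed, $\|b_x'\Psi\|\le\|c_x'\Psi\|+C$ is bounded in $L^4_{\rm loc}$ by Sobolev's inequality. So the last two terms of \eqref{wick} contribute $O(1/N)$. For the first term write
\[
(\alpha_N+k_N)(x,y)=\av{b_y'c_x'}-\av{(k_Nb'^*)_xb_y'} .
\]
The last expectation is $O(\|b_y'\Psi\|)$ and contributes $O(1/N)$. By \eqref{ccr}, $\av{b_y'c_x'}$ converges locally in $H^1_xL^2_y$. Since $N^{-1}v_N\lesssim|r|^{-2}1(|r|\lesssim1/N)$, Hardy's inequality and dominated convergence give \eqref{step2b}.

From now on $\Psi$ refers to this new state, and we drop the primes.

\emph{Step 3: the cubic correction.} Choose a tame $Y$ with $\tn{b-Y}_{\omega_0}$ small. By multiplying \eqref{sin} by a periodic cutoff, we arrange that $Y(X)$ vanishes near the faces of the cells. We also arrange that, for $X$ in a given cell, its test functions are supported in a fixed compact subset of the open cell. We have
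\[
\CC^Y=\CC_N+S,\qquad S(x)=2N^{-1/2}\int\nabla G_N(r)\phi(X)b_y^*Y(X)\,dy .
\]
We must cancel $S$, and the term $2w_N\phi Y$ in \eqref{RYk}.

Let $\eps=N^{-3/4}$, and let $S'$ be $S$ with $G_{N,\eps}$ in place of $G_N$. Let $F(x,y)=N^{-1/2}G_{N,\eps}(r)\phi(X)$, so that $\|F(x,\cdot)\|_2\lesssim N^{-7/8}$. In each cell take a smooth $0\le\zeta\le1$, supported in the open cell and equal to $1$ near all the supports just mentioned. Make this choice periodically. Define
\begin{gather*}
\sigma=e^{-\zeta/\log N},\qquad\Theta=\exp\Big(-\frac1{\log N}\int\zeta\,b_x^*b_x\,dx\Big),\\
\Xi=-\Theta\iint F(x,y)b_x^*b_y^*Y(X)\,dxdy-\text{adjoint},
\end{gather*}
where $X$ runs over the cell. Moving $\Theta b_x^*b_y^*$ to the other side of an inner product shows that $\|\Xi\|\lesssim N^{-7/8}\log N$.

The unitaries $e^\Xi$ of different cells act on different tensor factors. Our trial state is obtained by applying all of them to $\Psi$, and it is periodic. Only the cells in a fixed large cube $O$ affect the quantities in Proposition \ref{identity}. So let $\Xi$ now denote the sum over those cells, and define
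\[
\|\chi\|_\sharp^2=\|(1+\NN_O)\chi\|^2+\frac1N\int_O\|\nabla b_x\chi\|^2+\frac1{N^2}\iint_{O^2}v_N\|B\chi\|^2 .
\]
By Step 2, $\|\Psi\|_\sharp\lesssim1$. The norms of $\CC^Y\chi$ and $R^Y\chi$ over $Q$ are $\lesssim\sqrt N\|\chi\|_\sharp$.

For a single cell, the commutation relations give
\[
b_x\Xi=\sigma\Xi b_x+\Xi_x-2\sigma\Theta\int F(x,y)b_y^*Y(X)\,dy .
\]
Here $\Xi_x$ has the same form as $\Xi$, with $Y,Y^*$ replaced by their commutators with $b_x$, up to factors $\sigma$. In particular $\|\Xi_x\|+\|\nabla\Xi_x\|\lesssim N^{-7/8}\log N$. We differentiate this identity, and we also apply it twice. Using \eqref{tame} and the bound on $\nabla Y$, we find
\begin{align*}
\|(1+\NN_O)\Xi\chi\|&\lesssim N^{-3/4}\|\chi\|_\sharp,\\
\nabla b_x\Xi\chi&=-\sigma\Theta S'(x)\chi+O(N^{-1/3}\|\chi\|_\sharp)&&\text{in }L^2(dx),\\
N^{-1/2}B\,\Xi\chi&=-2\sigma^2w_N\phi\,\Theta Y\chi+O(N^{-1/3}\|\chi\|_\sharp)&&\text{in }L^2(v_Ndxdy),
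\end{align*}
where $\sigma,\Theta$ belong to the cell containing $x$. The displayed main terms arise when the gradient falls on $G_{N,\eps}$, and when both annihilation operators are contracted with $F$. Every other term is smaller by a factor $N^{-7/8}\log N$ than a quantity bounded by $\sqrt N\|\chi\|_\sharp$.

The kernel of $S'(x)$ is bounded in $L^2$. By \eqref{tame}, $\|S'\chi\|\lesssim\|\chi\|_\sharp$ and $\|\NN_O^{1/2}S'\Psi\|\lesssim1$. Consequently $\|\Xi\chi\|_\sharp\lesssim N^{-1/2}\|\chi\|_\sharp$, and
\[
\|(e^\Xi-1-\Xi)\Psi\|_\sharp\lesssim N^{-1}.
\]
Moreover $\|(S-S')\Psi\|\lesssim(N\eps)^{-1/2}\to0$. Since $(1-\Theta)^2\le\NN_O/\log N$, we may replace $\sigma$ and $\Theta$ by $1$ in the main terms when $\chi=\Psi$. Finally, $(K_N+S)\Xi\Psi$ and $N^{-1/2}k_N\Xi\Psi$ are $O(N^{-1/4})$. By \eqref{RYk} and \eqref{step2b}, we conclude that
\[
\CC^Ye^\Xi\Psi=\CC_N\Psi+o(1),\qquad R^Ye^\Xi\Psi=N^{-1/2}(A-B-Z)\Psi+o(1).
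\]
We also have $\|(1+\NN_O)(e^\Xi-1)\Psi\|\lesssim N^{-3/4}$. So the local limit, $n_N$ and $p_N$ are asymptotically unchanged, $q$ is bounded, and $\|m_N\|_{L^2(Q)}\lesssim N^{-1/4}$. Proposition \ref{identity}, \eqref{ABZ} and \eqref{step2} give
\[
\limsup|\E_N-e(\omega,\phi)|\le C\tn{b-Y}_{\omega_0}^2 ,
\]
with $C$ independent of $Y$. The right side is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{data}(c)]
The operator has compact resolvent, and the normalized projection onto its ground space is periodic. Its expectation is $L^3(\E_N+Mn_N)$ plus a constant. By (a) and \eqref{coercive}, $q$ is bounded for ground states, so a subsequence has a local limit $\omega_0$. By (b),
\[
\limsup(\E_N+Mn_N)\le e(\omega,\phi)+Mn(\omega)
\]
for every $\omega$. Taking $\omega=\omega_0$ gives $\limsup d_N\le0$. Then \eqref{liminf} shows that $\delta_N\to0$ and $d_N\to0$, which is \eqref{H2}. The minimizing property follows.
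\end{proof}

\section{The correction to the condensate}\label{s:final}

We now prove Theorem \ref{main}(c). Let $\gamma_t,\alpha_t$ be the second moments of $\omega_t$, and let $\Sigma^\eps$ be given by \eqref{source}. By \eqref{liminf} and \eqref{apriori}, the function
\[
E(t)=e(\omega_t,\phi(t))+Mn(\omega_t)
\]
is bounded on our time interval.

Besides the given sequence of solutions we use one \emph{auxiliary} sequence for each time $s$. Its data at time $s$ are provided by Theorem \ref{data}(b), applied to $\omega_s$ and $\phi(s)$. By \eqref{transport}, second moments at one time determine those at all times. So the limit of an auxiliary sequence has second moments $\gamma_t,\alpha_t$ at every time $t$. By \eqref{coercive} and \eqref{apriori}, $\limsup_N\sup_tq(t)$ is bounded by one constant for all these sequences.

For any one of them put
\[
d_N(t)=\E_N(t)+Mn_N(t)-E(t),\qquad\bar d(t)=\limsup_Nd_N(t).
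\]
By \eqref{liminf},
\begin{equation}\label{dbar}
\liminf_Nd_N(t)\ge0,\qquad\limsup_N\big(|\delta_N(t)|+\tn R_v^2\big)\lesssim\bar d(t).
\end{equation}

\begin{lemma}\label{close}
For each of these sequences and each smooth periodic $\theta$,
\[
\limsup_N\Big|\int_s^t\!\int_Q\bar\theta(\Sigma_N-\Sigma^\eps)\Big|\lesssim\eps^{1/2}+\Big|\int_s^t\bar d\,\Big| ,
\]
uniformly in $s$, $t$ and the sequence.
\end{lemma}

\begin{proof}
We start from \eqref{star}. The kernel $1_Q(X)(\bar\theta\bar\phi)(X)U_\eps(r)$ has operator norm $\lesssim\|U_\eps\|_1\lesssim1$. By \eqref{pair1}, $\int_Q\bar\theta\Sigma_N^\eps$ is the expectation of a form bounded by $C\NN_O+C_\eps$, with $C$ independent of $\eps$. By \eqref{defect}, at each time
\[
\limsup_N\Big|\int_Q\bar\theta(\Sigma_N^\eps-\Sigma^\eps)\Big|\lesssim\bar d .
\]

In $\av{b^*\varrho}$ write $b=(b-Y)+Y$, with $Y$ tame and independent of time. The first part contributes at most $C(\tn{b-Y}^2+\tn R_v^2)$. By \eqref{defect} and \eqref{dbar}, the upper limit of this is at most $C(\bar d+\tn{b-Y}_{\omega_t}^2)$, with $C$ independent of $Y$. Here $\omega_t$ is the limit of the sequence in question.

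The time integral of the second part tends to zero. Indeed, $Y(X)\Psi$ is Lipschitz in $X$ and $\tn\varrho$ is bounded, uniformly in $N$. A fine smooth partition of unity therefore lets us freeze $X$ in $Y(X)$ with an arbitrarily small error, and then Proposition \ref{weyl} applies.

All integrands are bounded for fixed $\eps$ and $Y$, so Fatou's lemma allows us to integrate the upper limits in time. Finally, $\int\tn{b-Y}_{\omega_t}^2dt$ can be made arbitrarily small by \eqref{sin} and dominated convergence.
\end{proof}

Define
\[
\Delta^\eps(t)=E(t)-2\Re\int_0^t\!\int_Q\bar u_M\Sigma^\eps .
\]
This is a bounded function for each $\eps$. By \eqref{dE} and Lemma \ref{close}, there is a constant $C_0$ such that
\begin{equation}\label{balance}
\limsup_N\big|d_N(t)-d_N(s)+\Delta^\eps(t)-\Delta^\eps(s)\big|\le C_0\Big(\eps^{1/2}+\Big|\int_s^t\bar d\,\Big|\Big).
\end{equation}
The next lemma is the energy identity for the limiting states.

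\begin{lemma}\label{energyid}
We have $|\Delta^\eps(t)-\Delta^\eps(0)|\lesssim\eps^{1/2}$.
\end{lemma}

\begin{proof}
Let $I$ be an interval of length at most $1/(4C_0)$, and let $o_I$ be the oscillation of $\Delta^\eps$ on $I$. Fix $s\in I$ and use the auxiliary sequence started at $s$. For this sequence $d_N(s)\to0$, so \eqref{balance} gives
\[
\sup_I\bar d\le o_I+C_0\eps^{1/2}+\tfrac14\sup_I\bar d .
\]
Since $\liminf d_N(t)\ge0$, \eqref{balance} also gives, for $t\in I$,
\[
\Delta^\eps(t)-\Delta^\eps(s)\le C_0\eps^{1/2}+\tfrac14\sup_I\bar d\le\tfrac13o_I+\tfrac43C_0\eps^{1/2}.
\]
This holds for all $s,t\in I$, in either order. Hence $o_I\le2C_0\eps^{1/2}$. A fixed number of such intervals covers the whole time interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Return to the given sequence, for which $d_N(0)\to0$. Use \eqref{balance} with $s=0$, apply Lemma \ref{energyid}, and let $\eps\to0$. This gives
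\[
\bar d(t)\le C_0\Big|\int_0^t\bar d\,\Big| .
\]
Since $\bar d$ is bounded and nonnegative, it vanishes. By \eqref{dbar}, \eqref{H2} holds for all $t$. Lemma \ref{compact} gives the convergence of $\gamma_N$ and $\alpha_N$.

Let $u$ solve \eqref{BdG}, with an arbitrary smooth periodic value at time $t$. Apply \eqref{dual}, and its analogue for \eqref{phi1}, to get
\[
\Im\int_Q\bar u(t)\big(m_N(t)-\mathcal U(t)m_N(0)-\phi_1^\eps(t)\big)=-\Re\int_0^t\!\int_Q\bar u(\Sigma_N-\Sigma^\eps).
\]
By Lemma \ref{close} with $\bar d=0$, the upper limit in $N$ of the modulus of the right side is $O(\eps^{1/2})$. Consequently the pairings of $u(t)$ with $\phi_1^\eps(t)$ are Cauchy as $\eps\to0$, and the pairings with $m_N(t)-\mathcal U(t)m_N(0)$ converge to the same limit. By the Banach--Steinhaus theorem, this limit is given by a distribution $\phi_1(t)$.
\end{proof}

\end{document}
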